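\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\tr}{\mathrm{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\title{Fock-Space Localization in an Interacting Quantum Dot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fock-space localization is proved for fermions at positive density on $N$ orbitals, with random orbital energies and an all-to-all Gaussian two-body interaction of strength $J$. Most eigenvectors are close to single Slater determinants if $J\le \exp(-B\log^3N)$, although the level spacing is exponentially small in $N$. If the dot also has a density-density interaction on a random graph, then $J\le N^{-B}$ suffices, and this is optimal up to the value of $B$. No hypothesis on level statistics is needed.
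\end{abstract}

\section{Introduction}

We prove that the highly excited states of a weakly interacting quantum dot are localized in Fock space. This phenomenon was predicted by Altshuler, Gefen, Kamenev and Levitov \cite{AGKL}; see also \cite{Aberg,JS}. The prediction is that an interaction can be enormously larger than the many-body level spacing and still fail to mix the unperturbed states.

Consider fermions $c_1,\dots,c_N$, with $n_i=c_i^*c_i$, and the Hamiltonian
\begin{equation}
H=D+JV,\qquad D=\sum_i\eps_in_i+U\sum_{i<j}u_{ij}n_in_j,\qquad V=\sum_\alpha v_\alpha A_\alpha .
\end{equation}
Here $\alpha$ runs over unordered pairs of two-element sets $\{i<j\}$, $\{k<l\}$, which may overlap or coincide, and $A_\alpha=c_i^*c_j^*c_lc_k+\mathrm{h.c.}$ The $\eps_i$ are uniform on $[-1,1]$, the $u_{ij}=u_{ji}$ are uniform on $\{0,1\}$, the $v_\alpha$ are standard Gaussian, and all are independent. For $U=0$ this is the usual fermionic quantum dot, a number-conserving form of the mass-deformed Sachdev--Ye--Kitaev (SYK) model.

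Fix the particle number between $N/4$ and $3N/4$, and let $\Omega\subset\{0,1\}^N$ be the corresponding set of occupation patterns. In the basis of Slater determinants $\delta_\tau$, $\tau\in\Omega$, the matrix $H$ is real symmetric. It is a tight-binding operator on a graph of degree at most $N^4$, with graph distance $d(\tau,\tau')=\lceil|\tau-\tau'|_1/4\rceil$.

\begin{theorem}\label{thm}
For every $b>0$ there are $B$ and $N_0$ with the following property. Let $N\ge N_0$, and suppose that either
\begin{align*}
\mathrm{(I)}\quad&U=0\ \text{ and }\ 0<J\le \exp(-B\log^3N),\quad\text{or}\\
\mathrm{(II)}\quad&N^{-3/2}\le U\le (10N)^{-1}\ \text{ and }\ 0<J\le N^{-B}.
\end{align*}
Then for each $\sigma\in\Omega$, with probability at least $1-N^{-b}$, $H$ has a simple eigenvalue whose normalized eigenvector $\psi_\sigma$ satisfies
\begin{equation}\label{main}
\Big(\sum_{\tau:\,d(\tau,\sigma)\ge k}|\psi_\sigma(\tau)|^2\Big)^{1/2}\le J^{k/3}+Je^{-N}\qquad\text{for all }k\ge1 .
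\end{equation}
\end{theorem}

In particular $|\psi_\sigma(\sigma)|^2\ge1-4J^{2/3}$, so $|\langle\delta_\sigma,e^{-itH}\delta_\sigma\rangle|^2\ge1-J^{1/2}$ for all times. Different patterns give different eigenvectors. By the Markov inequality, with probability at least $1-N^{-b/2}$ all but a fraction $N^{-b/2}$ of the eigenvectors are of this form. Thus the mean inverse participation ratio tends to $1$, and eigenstate thermalization fails at infinite temperature.

An elementary argument shows that $J$ has to decay at least as a power of $N$.

\begin{proposition}\label{converse}
There is a $c>0$ such that if $N$ is large, $0\le U\le(10N)^{-1}$, $J\ge N^{-2}$ and $\sigma\in\Omega$, then with probability at least $\frac12$ every normalized eigenvector has $|\psi(\sigma)|^2\le1-c$.
\end{proposition}

In case (II), therefore, the threshold for \eqref{main} lies between two powers of $N$. For $U=0$ the predicted threshold is $N^{-4}$ up to logarithms \cite{GMPB,MMTA}; the lack of a rigorous proof is pointed out in \cite{HKTM}. We do not obtain that exponent. Our $B$ is large, and for $U=0$ we reach quasi-polynomial rather than polynomial coupling. We know of no previous proof for this model beyond the exponentially small couplings covered by ordinary perturbation theory.

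Rigorous work on interacting systems has dealt with other situations. Localization is known for a fixed number of particles \cite{AW,CS}. For spin chains it is known under an assumption on level statistics \cite{ImbrieMBL,DHH}, and without that assumption on rare resonance-free intervals \cite{DGHP}. It holds in the quantum sun model, whose couplings decrease exponentially along the system \cite{DH}. There are also results at low energy for perturbed classical codes \cite{YNL} and for the quantum random energy model \cite{MW}. For the undeformed SYK model the eigenvectors are delocalized \cite{BC,He}.

If the energies $D(\tau)$ were independent, one could use fractional moments \cite{AM}. But there are exponentially many of them, and only $O(N^4)$ random parameters. Since balls in $\Omega$ grow exponentially, a chain of resonances must be shown to have probability exponentially small in its length. To get such bounds we use renormalized energies as integration variables and control the Jacobian, a technique employed for the Anderson model in \cite{Imbrie}. In that setting the Jacobian is close to the identity. Here the bare energies obey many linear relations, and all of the needed independence has to be extracted from the level shifts caused by $V$.

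In Section \ref{secJ} we show that the renormalized energies of large sets of patterns can be moved independently. In case (II) this happens at second order in $J$, and in case (I) at order $\log N$. Section \ref{secR} converts this into a bound on principal minors of the Green function, for sets that contain all the resonances relevant to them. In Section \ref{secC} such sets are found by a variational principle, and the bound is propagated by continuity in the imaginary part of the energy until we are below the level spacing.

\section{Short Distances}

\subsection{Scales}

In case (I) let $p$ be the smallest odd integer $\ge\log_2N$. In case (II) let $p=2$. After renaming $B$, we have in both cases $J\le N^{-Bp^2}$. Put
\begin{equation}
m=\log\frac1J,\quad K=10^6p,\quad \Delta=N^{-5K-b},\quad R=\Big\lceil\frac{100N}{m}\Big\rceil+K,\quad L=300R .
\end{equation}
Constants $c,C$ may depend on $b$, but not on $B$ or $N$. We take $B$ large, and then $N$ large. The letter $Q$ denotes any quantity bounded by $N^{Cp^2}$, such as $1/\Delta$. Thus $Q$ is smaller than any fixed negative power of $J$. Note that
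\begin{equation}\label{Lbounds}
L\log N\le CN/B,\qquad mL\le C(N+pm).
\end{equation}

Fix $\sigma\in\Omega$. For $S\subset\Omega$, let $\ell(S)$ be the least number of edges of a tree in $\Omega$ containing $S\cup\{\sigma\}$. Such a tree is covered by a closed walk of length $2\ell(S)$ from $\sigma$. Hence at most $N^{9\ell}$ sets have $\ell(S)=\ell\ge1$. The points of $S$ agree with $\sigma$ outside a set $P=P(S)$ of at most $4\ell(S)$ orbitals.

\subsection{Separation of Resonances}

With probability at least $1-N^{-b-1}$ we have
\begin{equation}\label{sep}
|D(\tau)-D(\tau')|\ge\Delta\qquad\text{whenever }0<d(\tau,\tau')\le K .
\end{equation}
Indeed, $D(\tau)-D(\tau')\in\eps\cdot y+U\mathbb Z$, where $y=\tau-\tau'\ne0$. There are at most $(2N+1)^{4K}$ vectors $y$, and for each of them $\mathrm{dist}(\eps\cdot y,U\mathbb Z)<\Delta$ has probability at most $N^2\Delta$. The discreteness of the $u_{ij}$ is what spares us a sum over $\tau$.

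\subsection{Renormalized Energies}

Assume \eqref{sep}, and let $B_\tau$ be the ball of radius $12p$ about $\tau$. We have $\|V\|\le N^4\|v\|_\infty$. So for complex $v$ with $\|v\|_\infty\le\Delta/(4JN^4)$, the restriction of $H$ to $B_\tau$ has exactly one eigenvalue $E_\tau(v)$ within $\Delta/2$ of $D(\tau)$, and it is analytic in $v$. Let $E^{\le p}_\tau$ be its Taylor polynomial of degree $p$ at $v=0$. For real $v$ with $\|v\|_\infty\le N$, let $\varphi_\tau(v)$ be the real normalized eigenvector with $\varphi_\tau(\tau)>0$, extended by zero. On this set, first-order perturbation theory and Cauchy estimates give
\begin{equation}\label{pert}
\partial_\alpha E_\tau=J\varphi_\tau^\tr A_\alpha\varphi_\tau,\qquad
\|\partial_\alpha\varphi_\tau\|\le QJ,\qquad
\|\nabla E_\tau-\nabla E_\tau^{\le p}\|\le QJ^{p+1}.
\end{equation}
All derivatives are with respect to $v$.

\section{The Jacobian}\label{secJ}

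Call $S\subset\Omega$ \emph{admissible} if $\ell(S)\le L$ and $2\le|S|\le2L/K$.

\begin{proposition}\label{propJ}
With probability at least $1-3N^{-b-1}$, \eqref{sep} holds, $\|v\|_\infty\le N$, and for every admissible $S$ and every unit vector $a\in\mathbb R^S$,
\begin{equation}\label{rank}
\Big\|\sum_{\tau\in S}a_\tau\nabla E_\tau(v)\Big\|\ge J^{p+1}.
\end{equation}
\end{proposition}

We treat the two cases in turn. In each we first fix $S$ and $a$, and afterwards take a union bound. Write $r=|S|$. By \eqref{Lbounds}, $r$ and $|P|$ are at most $N/\log N$.

\subsection{Second-Order Shifts: Case (II)}

We will use a simple covering estimate several times.

\begin{lemma}\label{cover}
Let $\nu$ be a measure, and let $Z_1,\dots,Z_n$ be independent random sets with $\nu(Z_i)\le\delta$. Suppose that $\mathbb E\,\nu(Z_i\setminus W)\ge\delta/8$ for every fixed $W$ with $\nu(W)\le\frac14$. Then $\nu(\bigcup Z_i)\ge\min(\frac14,n\delta/512)$, except with probability $e^{-n/128}$.
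\end{lemma}

\begin{proof}
Reveal the sets in order. As long as the union has measure at most $\frac14$, the next set adds at least $\delta/16$ with conditional probability at least $\frac1{16}$. Apply the Chernoff bound.
\end{proof}

Choose disjoint sets $I_1,\dots,I_4$ of $n_0=\lfloor N/10\rfloor$ orbitals outside $P$, with $I_1,I_2$ empty and $I_3,I_4$ occupied in $\sigma$. A \emph{move} $Y=(i_1,\dots,i_4)\in I_1\times\dots\times I_4$ transfers two particles from $i_3,i_4$ to $i_1,i_2$. Applied to $\tau\in S$, it changes $D$ by
\[
\omega_Y(\tau)=e_Y+Uk_Y(\tau),\qquad e_Y=\eps_{i_1}+\eps_{i_2}-\eps_{i_3}-\eps_{i_4},
\]
where $k_Y(\tau)$ is an integer determined by $u$, and $|k_Y(\tau)|\le3N$. We claim that, except with probability $e^{-cN}$, some move satisfies
\begin{equation}\label{goodmove}
\Big|\sum_\tau\frac{Ua_\tau}{\omega_Y(\tau)}\Big|\ge\frac1N,\qquad\max_{\tau\in S}\frac{U}{|\omega_Y(\tau)|}\le20\log N .
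\end{equation}

\textit{Using the $u$'s.} For $i\notin P$ the vectors $\xi_i=(u_{ij})_{j\in P}\in\mathbb F_2^P$ are independent and uniform. With $\xi_Y=\xi_{i_1}+\dots+\xi_{i_4}$ we have
\[
k_Y(\tau)-k_Y(\sigma)\equiv\xi_Y\cdot(\tau-\sigma)\pmod 2 .
\]
Let $\hat a(\xi)=\sum_\tau a_\tau(-1)^{\xi\cdot(\tau-\sigma)}$. The mean of $\hat a^2$ is $1$, and $\hat a^2\le r$. So $\Gamma=\{\hat a^2\ge\frac12\}$ has density at least $1/(2r)$. By Lemma \ref{cover}, $\bigcup_{i\in I_4}(\Gamma+\xi_i)$ has density at least $\frac14$, except with probability $e^{-cN}$. Call $(i_1,i_2,i_3)$ \emph{good} if some $i_4$ gives $\xi_Y\in\Gamma$, and fix the first such $i_4$. By the Chernoff bound, except with probability $e^{-cN}$, every pair $(i_1,i_2)$ belongs to at least $n_0/8$ good triples.

For a good triple let $w_k$ be the sum of the $a_\tau$ with $k_Y(\tau)=k$, and let $k_*$ maximize $|w_k|$. At most $r$ of the $w_k$ are nonzero, and $|\sum(-1)^kw_k|\ge2^{-1/2}$. Hence $|w_{k_*}|\ge1/(2r)$. Put $h=1/(20\log N)$. If $y=e_Y/U+k_*$ lies in $[h,2h]$, then
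\[
\Big|\sum_k\frac{w_k}{y+k-k_*}\Big|\ge|w_{k_*}|\Big(\frac1{2h}-\sum_{j=1}^N\frac4j\Big)\ge\frac1N,
\]
and \eqref{goodmove} holds. Thus \eqref{goodmove} holds when $\eps_{i_1}+\eps_{i_2}-\eps_{i_3}$ lies in a certain interval $Z(i_1,i_2,i_3)\subset[-\frac32,\frac32]$ of length $Uh$. This interval depends only on $u$ and $\eps_{i_4}$.

\textit{Using the $\eps$'s.} A point of $[-\frac32,\frac32]$, translated by $\pm\eps_i$, lands in $[-1,1]$ with probability at least $\frac14$, and its density is at most $\frac12$. So Lemma \ref{cover} applies to random translates of subsets of $[-\frac32,\frac32]$ of equal measure, with $\nu$ Lebesgue measure on $[-1,1]$. Condition on $u$ and the energies in $I_4$, and reveal the energies in $I_3$ and then $I_2$. Except with probability $e^{-cN}$, all the sets
\begin{align*}
Z(i_1,i_2)&=[-1,1]\cap\bigcup_{i_3\ \mathrm{good}}\big(Z(i_1,i_2,i_3)+\eps_{i_3}\big),\\
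Z(i_1)&=[-1,1]\cap\bigcup_{i_2}\big(Z(i_1,i_2)-\eps_{i_2}\big)
\end{align*}
have measure at least $cNUh$ and $\min(\frac14,cN^2Uh)=\frac14$, respectively. Finally $\eps_{i_1}\in Z(i_1)$ for some $i_1$, except with probability $(7/8)^{n_0}$. This proves the claim.

Now sum over admissible $S$, and over $a$ in an $N^{-2}$-net of the unit sphere. By \eqref{Lbounds} there are at most $e^{CN/B}$ terms, so the failure probability is still $e^{-cN}$. The second bound in \eqref{goodmove} controls the passage from the net to the sphere. We find that every unit vector $a$ has a move with $|\sum a_\tau/\omega_Y(\tau)|\ge1/(2NU)\ge1$.

Let $v_Y$ be the coupling that produces the move $Y$. It enters $E_\tau^{\le2}$ only through the term $-J^2v_Y^2/\omega_Y(\tau)$. Except with probability $N^{-b-1}$, all couplings obey $N^{-b-5}\le|v_\alpha|\le N$. Then \eqref{pert} gives
\[
\Big|\sum_\tau a_\tau\partial_YE_\tau\Big|\ge2J^2N^{-b-5}-QJ^3\ge J^3,
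\]
which proves Proposition \ref{propJ} in case (II).

\subsection{High-Order Shifts: Case (I)}

For $U=0$ the second-order shift is a polynomial of bounded degree in $\tau$, and this is not enough. The next lemma shows that logarithmic degree suffices. Its proof is the halving argument of \cite{WY}.

\begin{lemma}\label{halving}
There is a set $T\subset P$ with $|T|\le p$ and $\big|\sum_\tau a_\tau\prod_{j\in T}\tau_j\big|\ge N^{-Cp}$.
\end{lemma}

\begin{proof}
Start with $S_0=S$. Given $S_k$, let $\mu_k=\max_{S_k}|a_\tau|$, and stop if $|\sum_{S_k}a_\tau|\ge\mu_k/2$. Otherwise $S_k$ contains two points with $|a_\tau|\ge\mu_k/(2r)$. Split $S_k$ according to the occupation of an orbital where these two differ, and let $S_{k+1}$ be the smaller part. Then $\mu_{k+1}\ge\mu_k/(2r)$, and the process stops at some $k\le\log_2r\le p$. On $S$, the indicator of $S_k$ is a product of $k$ factors $\tau_j$ or $1-\tau_j$. Expand it into at most $r$ monomials, and use $\mu_0\ge r^{-1/2}$.
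\end{proof}

We also need a sublevel bound that is uniform in the lower-order terms. The proof is a comparison of determinants of the kind used in the theory of transfinite diameter \cite{Zah}.

\begin{lemma}\label{monic}
Let $h_1,\dots,h_n$ be real polynomials on $\mathbb R^n$, where $h_g-y_g^s$ has total degree less than $s$. For $0<\delta\le1$, the set $Z=\{y\in[-1,1]^n:\max_g|h_g(y)|\le\delta\}$ has measure
\[
|Z|\le4^n\delta^{\,n/(2s(1+\log n))}.
\]
\end{lemma}

\begin{proof}
Assume $|Z|>0$, and use the $L^2$ norm of normalized Lebesgue measure on $Z$. By H\"older's inequality, a monic polynomial $f$ of degree at most $k$ in one variable has $\int_{-1}^1|f|^{-1/(2k)}\le4$. Let $f$ now be a polynomial in $n$ variables with lexicographically leading term $y^\beta$, and put $k(\beta)=\max(1,\beta_1,\dots,\beta_n)$. Integrating one variable at a time, we get $\int_{[-1,1]^n}|f|^{-1/(2k(\beta))}\le4^n$. Jensen's inequality then gives $\|f\|\ge(4^{-n}|Z|)^{2k(\beta)}$.

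Consider the volume spanned in $L^2$ by the monomials $y^\beta$ with $|\beta|\le j$. Gram--Schmidt in lexicographic order bounds it from below. The polynomials $\prod_gy_g^{\beta_g\bmod s}h_g^{\lfloor\beta_g/s\rfloor}$ span the same volume, because each equals $y^\beta$ plus terms of lower total degree. Their norms are at most $\delta^{|\beta|/s-n}$. Hence
\[
\prod_{|\beta|\le j}(4^{-n}|Z|)^{2k(\beta)}\le\prod_{|\beta|\le j}\delta^{|\beta|/s-n}.
\]
Let $j\to\infty$. The ratio $\sum k(\beta)/\sum|\beta|$ tends to the mean of the largest coordinate of a uniform point of the standard simplex. This mean is $n^{-1}\sum_{i\le n}i^{-1}\le(1+\log n)/n$.
\end{proof}

Fix $\eps$ satisfying \eqref{sep}, and let $j_0\notin P$ be an occupied orbital. Let $j_1,\dots,j_p$ list the elements of $T$, followed by copies of $j_0$. Outside $P\cup\{j_0\}$ choose $n=\lfloor N/(10p)\rfloor$ disjoint \emph{rings}. A ring consists of orbitals $i_0,\dots,i_{p-1},i_p=i_0$, with $i_0$ occupied in $\sigma$ and the others empty. To the ring we attach the $p$ distinct couplings $v_\alpha$ for which
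\[
A_\alpha=\pm n_{j_k}(c_{i_k}^*c_{i_{k-1}}+\mathrm{h.c.}),\qquad k=1,\dots,p.
\]
Let $e_g$ be the indicator vector of the couplings of the $g^{\mathrm{th}}$ ring. Decompose $v=v^\perp+\sum_gt_ge_g$ orthogonally. The $t_g$ are Gaussian with variance $1/p$, and are independent of each other and of $v^\perp$.

Suppose for the moment that $v^\perp=0$. Then all occupations outside the rings are conserved, and each ring carries one free particle. The characteristic polynomial of its one-particle Hamiltonian is even in $t_g$, apart from the term $\pm2(Jt_g)^p\prod_{j\in T}\tau_j$ that comes from going around the ring. Since $p$ is odd, the coefficient of $t_g^p$ in the eigenvalue near $\eps_{i_0}$ is
\[
\pm2J^p\prod_{j\in T}\tau_j\ \prod_{k=1}^{p-1}(\eps_{i_0}-\eps_{i_k})^{-1},
\]
with a sign independent of $\tau$. The shifts of different rings add. The resulting many-body eigenvector is $O(|t|^{12p})$ outside $B_\tau$, so its eigenvalue has Taylor polynomial $E_\tau^{\le p}$.

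Restoring $v^\perp$ changes only terms of degree less than $p$ in $t$. By Lemma \ref{halving},
\[
\sum_\tau a_\tau E_\tau^{\le p}=\sum_g\kappa_gt_g^p+(\text{terms of degree}<p\text{ in }t),\qquad|\kappa_g|\ge J^p/Q .
\]
Put $t=Ny$, and let $h_g(y)$ be the $t_g$-derivative of this polynomial divided by $p\kappa_gN^{p-1}$. If $\|v\|_\infty\le N$ and $\|\sum a_\tau\nabla E_\tau\|\le2J^{p+1}$, then $y\in[-1,1]^n$, and \eqref{pert} gives $|h_g(y)|\le QJ\le J^{1/2}$ for all $g$. Apply Lemma \ref{monic} with $s=p-1$, noting that $1+\log n\le p$. The probability of this event is at most
\[
(4N\sqrt p)^nJ^{n/(4p^2)}\le\exp\Big(N-\frac{mN}{80p^3}\Big).
\]
Sum over admissible $S$, and over $a$ in a $J^{p+1}$-net. By \eqref{Lbounds} the number of terms is at most $N^{10L}J^{-4pL/K}\le e^{C(N+pm)}$. Since $m\ge Bp^3/2$, the sum is at most $e^{-N}$. The matrix $(\partial_\alpha E_\tau)_{\tau\in S,\alpha}$ has norm at most $1$, so \eqref{rank} follows for all unit vectors. This completes the proof of Proposition \ref{propJ}. \qed

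\section{Resonant Sets}\label{secR}

\subsection{Effective Hamiltonian}

In this section we assume \eqref{sep} and $\|v\|_\infty\le N$. Let $\Lambda$ be the ball of radius $2R$ about $\sigma$, and let $\chi$ be the indicator of its outer part $\{d(\cdot,\sigma)>R\}$. Define
\[
M=H_\Lambda-iJ^{5p}\chi-\zeta,\qquad G=M^{-1},
\]
where $H_\Lambda$ is the restriction of $H$, and $\zeta=E+i\eta$ with
\[
E\in\cI=[D(\sigma)-\Delta/4,\,D(\sigma)+\Delta/4],\qquad\eta_0:=J^{R/10}\le\eta\le1 .
\]
We have $M^\tr=M$, and every principal submatrix of $M$ has an inverse of norm at most $1/\eta$. The \emph{resonant set} is
\[
\cR=\{\tau\in\Lambda:|D(\tau)-D(\sigma)|<\Delta/2\}.
\]
It contains $\sigma$, and by \eqref{sep} its points are more than $K$ apart. Following a closed walk around a tree, we see that
\begin{equation}\label{dilute}
|S|\le2\ell(S)/K\qquad\text{if }S\subset\cR,\ S\not\subset\{\sigma\}.
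\end{equation}

For $S\subset\cR$, let $G_S$ be the principal submatrix of $G$, and put
\[
g(S)=|\det G_S|,\qquad g(\varnothing)=1,\qquad F_S=G_S^{-1}.
\]
Let $X_S$ be the $\Lambda\times S$ matrix that is the identity on the rows in $S$, and for which $MX_S$ vanishes outside $S$. Let $G^{(S)}$ be the inverse of the restriction of $M$ to $\Lambda\setminus S$, extended by zero. The Schur complement formulas read
\begin{equation}\label{schur}
MX_S=F_S,\qquad G=X_SG_SX_S^\tr+G^{(S)} .
\end{equation}

A \emph{chain} is a sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ of distinct points of $\cR$, with $n\ge0$. Its length is $|\gamma|=\sum d(\gamma_{i-1},\gamma_i)\ge nK$. The self-avoiding walk expansion \cite{Feenberg} turns bounds on minors into decay.

\begin{lemma}\label{chain}
Let $\tau\in S\subset\cR$. Suppose that $g(S\cup\gamma)\le AJ^{-3|\gamma|/10}$ for every chain that starts at $\tau$ and does not return to $S$. Then
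\[
g(S)\sum_{\rho:\,d(\rho,\tau)\ge k}|X_S(\rho,\tau)|\le AJ^{k/2},\qquad k\ge1 .
\]
\end{lemma}

\begin{proof}
Outside $\cR$ we have $|D-E|\ge\Delta/4$, so $G^{(\cR)}$ has a Neumann series in $JV$ with ratio $QJ$. Therefore the entries $X_\cR(\rho,\rho')$, and the off-diagonal entries $F_\cR(\rho,\rho')$, are bounded by $J^{0.9\,d(\rho,\rho')}$.

Let $y$ be the restriction of $X_S\delta_\tau$ to $\cR$. Then $X_S\delta_\tau=X_\cR y$, and $F_\cR y$ vanishes on $\cR\setminus S$. Solve for $y$ by Cramer's rule, and expand the cofactors in self-avoiding paths. By Jacobi's identity, the principal minor of $F_\cR$ on $\cR\setminus S'$ equals $\det F_\cR\det G_{S'}$. We obtain
\[
X_S(\rho,\tau)=\sum_\gamma(-1)^nX_\cR(\rho,\gamma_n)\prod_{i=1}^nF_\cR(\gamma_i,\gamma_{i-1})\,\frac{\det G_{S\cup\gamma}}{\det G_S},
\]
where the sum is over the chains in the statement. At most $(2N^4)^j$ pairs $(\gamma,\rho)$ have $|\gamma|+d(\gamma_n,\rho)=j$, since such a pair is specified by a walk of length $j$ with marked vertices. Finally $\sum_{j\ge k}(2N^4J^{0.6})^j\le J^{k/2}$.
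\end{proof}

We say that $S\subset\cR$ is \emph{saturated} at $(v,\zeta)$ if for every $\tau\in S$,
\begin{equation}\label{sat}
|F_S(\tau,\tau)|\le J^{6p},\qquad\sum_{\rho:\,d(\rho,\tau)\ge k}|X_S(\rho,\tau)|\le J^{k/2}\quad(k\ge1).
\end{equation}
By \eqref{schur}, the off-diagonal entries of $F_S$ are then at most $J^{K/2}$. So a saturated set with $|S|\le N$ satisfies
\begin{equation}\label{norms}
\|X_S\|\le2,\qquad\|F_S\|\le2J^{6p}.
\end{equation}

\subsection{Probabilities of Saturated Sets}

The next estimate is a multi-level Wegner bound, in the sense of \cite{Minami,CGK}. It holds for all energies at once. The price is one factor $1/\eta$, since $E$ can always be tuned to one resonance.

\begin{proposition}\label{propW}
On the event of Proposition \ref{propJ}, apart from a subset of probability at most $J$, the following holds for all $\zeta$ in the range above. Every saturated set $S$ with $\ell(S)\le L$ obeys
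\begin{equation}\label{wegner}
\eta\,g(S)\le J^{-\ell(S)/200}.
\end{equation}
\end{proposition}

\begin{proof}
Condition on $\eps$ and $u$; this fixes $\cR$. The bound is automatic if $|S|\le1$. So fix $S\subset\cR$ with $r=|S|\ge2$ and $\ell=\ell(S)\le L$. By \eqref{dilute}, $S$ is admissible and $\ell\ge K$. The events below are semialgebraic, hence measurable.

\textit{Approximate eigenvectors.} Suppose that $S$ is saturated, and let $\xi=X_S\delta_\tau$. Then $F_S(\tau,\tau)=\xi^*M\xi$. Taking imaginary parts gives $\eta+J^{5p}\chi(\tau)\le J^{6p}$. Hence $\chi(\tau)=0$, $B_\tau\subset\Lambda$, and $\|(H_\Lambda-E)\xi\|\le3J^{5p}$. The part of $\xi$ outside $B_\tau$ has norm at most $J^{6p}$. Apart from $E_\tau$, the eigenvalues of $H$ restricted to $B_\tau$ are at least $\Delta/5$ away from $E$. It follows that $\|\xi-z_\tau\varphi_\tau(v)\|\le QJ^{5p}$ for some $z_\tau$ with $\frac12\le|z_\tau|\le2$.

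Put $\tilde X=X_S\diag(1/z_\tau)$, and let $s_1\le\dots\le s_r$ be the singular values of $M\tilde X$. Then $s_1\ge\eta/2$. With $q=\lfloor1/J\rfloor$, define
\[
k_j=\#\{i:s_i\le q^{-j}\},\qquad t=\sum_{j\ge1}(k_j-1)_+ .
\]
We have $\eta g(S)\le2^{r+1}\prod_{i\ge2}s_i^{-1}\le J^{-2r-t}$. By \eqref{dilute}, failure of \eqref{wegner} forces $t\ge\ell/400$.

\textit{Change of variables.} Let $\cJ(v)=(\partial_\alpha E_\tau)$ be the Jacobian matrix, with rows $\tau\in S$. Choose a set $\cA$ of $r$ columns whose minor is largest in absolute value. By Cramer's rule, every other column is a combination of these with coefficients bounded by $1$; this is the maximal-volume principle \cite{GT}. So \eqref{rank} implies
\begin{equation}\label{inv}
\|\cJ_\cA(v)^{-1}\|\le N^3J^{-p-1}.
\end{equation}
There are at most $N^{4r}$ possibilities for $\cA$. Fix one, and fix the couplings outside it. Cover $[-N,N]^\cA$ by at most $(3NJ^{-5p})^r$ cubes of side $J^{5p}$. It is enough to consider a cube that contains a point $v^0\in[-N,N]^\cA$ satisfying \eqref{inv}. In this cube we use the coordinates
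\[
x=\cJ_\cA(v^0)(v-v^0)\in[-1,1]^S .
\]

Let $\Phi$ be the matrix with columns $\varphi_\tau(v^0)$. Take two points $(v,\zeta)$, $(v',\zeta')$ at which $S$ is saturated, with $v,v'$ in the cube. Both $\tilde X$ and $\tilde X'$ are within $QJ^{5p}$ of $\Phi$. The balls $B_\tau$ are disjoint and not adjacent, so \eqref{pert} gives
$\Phi^\tr(M-M')\Phi=\diag(x-x')-(\zeta-\zeta')$.
Also $\|M-M'\|\le QJ^{-p}\|x-x'\|_\infty+|\zeta-\zeta'|$. Therefore
\begin{equation}\label{twopoint}
\big\|\tilde X'^{\,\tr}(M-M')\tilde X-\diag(x-x')+(\zeta-\zeta')\big\|\le J\big(\|x-x'\|_\infty+|\zeta-\zeta'|\big).
\end{equation}
This requires nothing of the points between the two.

\textit{Covering.} Partition $(x,E)$-space into nested cells of side $q^{-j}$, $j\ge0$. Fix $j\ge1$ and $k\ge2$, put $\delta=q^{-j}$, and consider saturated points with $k_j=k$. At such a point $\eta\le2\delta$, and $\|M\tilde Xf\|\le\delta\|f\|$ on a subspace of $\mathbb C^S$ of dimension $k$. Maximizing a minor again, we find a $k$-element set $S'\subset S$ and a basis $(f^\beta)_{\beta\in S'}$ of this subspace with $f^\beta|_{S'}=\delta_\beta$ and $\|f^\beta\|_\infty\le1$.

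Take two such points with the same $S'$. Suppose that $E$ and the coordinates of $x$ outside $S'$ lie in the same $\delta$-intervals for both. Since $M'$ is symmetric,
\[
|(f'^\beta)^\tr\tilde X'^{\,\tr}(M-M')\tilde Xf^\beta|\le4r\delta .
\]
Then \eqref{twopoint} gives $|x_\beta-x'_\beta|\le8r\delta+rJ(\|x-x'\|_\infty+3\delta)$ for every $\beta\in S'$, and so $\|x-x'\|_\infty\le10r\delta$. Consequently, inside a cell of side $q\delta$, the points with $k_j=k$ meet at most
\[
r^k\,q^{r+1-k}\,(12r)^k\le q^r(N^6/q)^{k-1}
\]
cells of side $\delta$.

Now fix the nonincreasing sequence of those $k_j$ that are at least $2$. Start from at most $3^{r+1}$ unit cells, and apply the last bound for $j=1,2,\dots$ in turn. The points with this sequence project to a set of $x$ of measure at most $3^{r+1}(N^6/q)^t$. At most $2^t$ sequences have a given value of $t$. So the set of $x$ that admit a saturated point with $t\ge\ell/400$ has measure at most $3^{r+1}J^{\ell/800}$.

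Return to the variables $v$ by \eqref{inv}, bound the Gaussian density by $1$, and sum over the cubes and over $\cA$. The probability that \eqref{wegner} fails for $S$ is at most
\[
N^{4r}(3NJ^{-5p})^r(N^3J^{-p-1})^r\,3^{r+1}J^{\ell/800}\le J^{\ell/800-7pr}\le J^{\ell/1000},
\]
where we used \eqref{dilute}. Finally $\sum_{\ell\ge K}N^{9\ell}J^{\ell/1000}\le J$.
\end{proof}

\section{Conclusion of Proof}\label{secC}

\subsection{Bounds on All Minors}

We work on the event where the conclusions of Propositions \ref{propJ} and \ref{propW} hold.

\begin{proposition}\label{propM}
For all $E\in\cI$, $\eta\in[\eta_0,1]$ and $S\subset\cR$,
\begin{equation}\label{minors}
\eta\,g(S)\le J^{-\ell(S)/10}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $E$. The bound holds at $\eta=1$, and the left side is continuous in $\eta$. So it suffices to prove \eqref{minors} at a given $\eta$ under the assumption that
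\begin{equation}\label{boot}
\eta\,g(S)\le2J^{-\ell(S)/10}\qquad\text{for all }S\subset\cR .
\end{equation}

\textit{Small sets.} Let $S_0\subset\cR$ have $\ell_0=\ell(S_0)\le102R$. Choose $S\subset\cR$ to maximize
\[
g(S)\,J^{\ell(S\cup S_0)/5+6p|S|},
\]
and put $\ell=\ell(S\cup S_0)$. Comparison with the empty set, together with \eqref{boot}, gives $J^{\ell_0/5}\le2\eta^{-1}J^{\ell/10}$. Since $\eta\ge J^{R/10}$, we get $\ell\le2\ell_0+2R\le206R\le L$.

The maximizer is saturated. Indeed, comparison with $S\setminus\{\tau\}$ gives
$|F_S(\tau,\tau)|=g(S\setminus\{\tau\})/g(S)\le J^{6p}$.
Adding a chain that starts in $S$ increases $\ell$ by at most $|\gamma|$, and $|S|$ by at most $|\gamma|/K$. So $g(S\cup\gamma)\le g(S)J^{-3|\gamma|/10}$, and Lemma \ref{chain} supplies the second condition in \eqref{sat}.

We may therefore use \eqref{wegner}. Comparison with $S_0$ yields
\[
\eta\,g(S_0)J^{\ell_0/5+6p|S_0|}\le\eta\,g(S)J^{\ell/5}\le J^{\ell/5-\ell/200}\le J^{\ell_0/5-\ell_0/200}.
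\]
By \eqref{dilute} this proves \eqref{minors} for $S_0$, the case $S_0\subset\{\sigma\}$ being trivial.

\textit{Large sets.} Let $\vol(S_0)$ be the volume spanned by the columns $G\delta_\tau$, $\tau\in S_0$. It dominates $g(S_0)$, and unlike $g$ it is submultiplicative over disjoint unions. We first estimate it for $S_0$ as above.

For $\tau\in S_0\setminus S$ we have $G^{(S)}\delta_\tau=G^{(S)}(\tau,\tau)X_{S\cup\{\tau\}}\delta_\tau$, with $|G^{(S)}(\tau,\tau)|=g(S\cup\{\tau\})/g(S)$. By maximality, Lemma \ref{chain} applies to $S\cup\{\tau\}$ with $A=J^{-6p}g(S)$. Hence $\|G^{(S)}\delta_\tau\|\le2J^{-6p}$. Let $\lambda_i$ be the $i^{\mathrm{th}}$ largest singular value of $G_S$, or $0$ if $i>|S|$. By \eqref{schur} and \eqref{norms}, the $i^{\mathrm{th}}$ largest singular value of the matrix $(G\delta_\tau)_{\tau\in S_0}$ is at most
\[
4\lambda_i+2\sqrt NJ^{-6p}\le J^{-7p}\max(1,\lambda_i).
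\]
Since $\lambda_i\ge1$ for $i\le|S|$, we conclude from \eqref{wegner} that
\begin{equation}\label{volume}
\vol(S_0)\le J^{-7p|S_0|}g(S)\le J^{-7p|S_0|-2R}.
\end{equation}

Now let $S_1\subset\cR$ have $\ell_1=\ell(S_1)>100R$. Cut a walk of length $2\ell_1$ covering $S_1$ into at most $3\ell_1/(100R)$ pieces of length at most $100R$. As $\Lambda$ has radius $2R$, this partitions $S_1$ into sets $S_0$ with $\ell(S_0)\le102R$. By \eqref{volume} and \eqref{dilute},
\[
g(S_1)\le\prod\vol(S_0)\le J^{-7p|S_1|-6\ell_1/100}\le J^{-\ell_1/10}. \qedhere
\]
\end{proof}

\subsection{Construction of the Eigenvector}

\noindent\textit{Proof of Theorem \ref{thm}.}
Take $\eta=\eta_0$, and note that $\eta_0\le e^{-10N}J^{K/10}$. By \eqref{minors}, Lemma \ref{chain} applies with $S=\{\sigma\}$ and $A=1/\eta_0$. It gives
\[
\sum_{\rho:\,d(\rho,\sigma)\ge k}\eta_0|G(\rho,\sigma)|\le J^{k/2},\qquad k\ge1,\ E\in\cI .
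\]
Let $\cG=(H-\zeta)^{-1}$ be the resolvent on all of $\Omega$, and put $f_E=\eta_0\cG\delta_\sigma$. We have $\|(H-\zeta)G\delta_\sigma-\delta_\sigma\|\le\|\chi G\delta_\sigma\|\le\eta_0^{-1}J^{R/2}=\eta_0^4$. Hence
\begin{equation}\label{tail}
\|\mathbf 1_{d(\cdot,\sigma)\ge k}\,f_E\|\le J^{k/2}+\eta_0^4,\qquad\|(H-E)f_E\|\le\eta_0 .
\end{equation}

Next we find an energy at which $f_E(\sigma)$ is not too small. At least half of the spectral measure of $\delta_\sigma$ lies within $2JN^5$ of $D(\sigma)$, so $\eta_0\int_\cI\|\cG\delta_\sigma\|^2dE\ge1$. The eigenfunction expansion gives $\int_\cI|\cG(\rho,\sigma)|\,dE\le3\log(1/\eta_0)\le J^{-1/20}$ for each $\rho$. Therefore
\[
\sum_{\rho\in\Omega}\ \sup_{E\in\cI}|f_E(\rho)|\ge J^{1/20}.
\]
By \eqref{tail}, the terms $\rho\ne\sigma$ contribute at most $\sum_{k\ge1}N^{4k}J^{k/2}+2^N\eta_0^4\le J^{1/3}$. So $|f_E(\sigma)|\ge J^{1/10}$ for some $E$. Put $w=f_E/f_E(\sigma)$ and $\delta=\eta_0^{1/2}$. Then
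\begin{equation}\label{quasi}
w(\sigma)=1,\qquad\|w-\delta_\sigma\|\le J^{1/3},\qquad\|(H-E)w\|\le\delta^2J^{-1/10}\le\delta .
\end{equation}

It remains to exclude that $w$ is shared among several eigenvectors. Let $H^\circ$ be the restriction of $H$ to $\Omega\setminus\{\sigma\}$. Consider the event that some pair $(E,w)$ satisfies \eqref{quasi}, and $H^\circ$ has an eigenvalue within $\delta$ of $E$. Replace $\eps_i$ by $\eps_i+t(1-2\sigma_i)$. Up to a scalar, which we drop, this adds $t\Theta$ to $H$, where $\Theta(\tau)=|\tau-\sigma|_1$. Let $(E,w)$, $(E',w')$ satisfy \eqref{quasi} at $t$, $t'$. Then
\[
\big|(E-E')\,w'^{\,\tr} w-(t-t')\,w'^{\,\tr}\Theta w\big|\le4\delta .
\]
Since $|w'^{\,\tr} w|\ge\frac12$ and $|w'^{\,\tr}\Theta w|\le NJ^{2/3}$, we get $|E-E'|\le|t-t'|+8\delta$. On the other hand, each ordered eigenvalue of $H^\circ$ increases at rate at least $2$. So the values of $t$ at which a given one is within $\delta$ of such an $E$ form a set of diameter at most $10\delta$. Sum over the eigenvalues, and integrate over the directions transverse to $t$. The event has probability at most $10\cdot4^N\delta\le e^{-N}$.

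Outside this event, interlacing shows that $H$ has at most one eigenvalue in $[E-\delta,E+\delta]$, counting multiplicity. By \eqref{quasi}, $w$ is within $\delta J^{-1/10}$ of the spectral subspace of this interval. So that subspace is spanned by a single normalized eigenvector $\psi_\sigma$, and \eqref{tail} gives
\[
\|\mathbf 1_{d(\cdot,\sigma)\ge k}\,\psi_\sigma\|\le2J^{-1/10}(J^{k/2}+\eta_0^4+\delta)\le J^{k/3}+Je^{-N}.
\]
The excluded events have total probability at most $3N^{-b-1}+J+e^{-N}\le N^{-b}$. \qed

\subsection{Larger Couplings}

\noindent\textit{Proof of Proposition \ref{converse}.}
Put $V'=V-V(\sigma,\sigma)$. Let $x,x'$ be independent samples from the spectral measure of $H-H(\sigma,\sigma)$ in the state $\delta_\sigma$, and let $m_k$ denote its moments. Then $m_1=0$ and $m_2=J^2\|V'\delta_\sigma\|^2$. There are at least $cN^4$ two-particle moves from $\sigma$, so $m_2\ge cJ^2N^4$ with probability tending to $1$. Since $|D(\tau)-D(\sigma)|\le5$ for neighbors $\tau$ of $\sigma$, we have
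\[
m_4^{1/2}\le5m_2^{1/2}+J^2\|V'^2\delta_\sigma\| .
\]
Wick's theorem gives $\mathbb E\|V'^2\delta_\sigma\|^2\le CN^8$. So for $J\ge N^{-2}$ we have $m_4\le Cm_2^2$ with probability at least $\frac12$. For such a realization of $H$, the Schwarz inequality gives
\[
2m_2=\mathbb E(x-x')^2\le\big(16\,m_4\,\mathbb P(x\ne x')\big)^{1/2}.
\]
Hence $|\psi(\sigma)|^4\le\mathbb P(x=x')\le1-c$ for every normalized eigenvector $\psi$. \qed

\end{document}
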